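\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title{On the exact lowest size of supports of solutions to the discrete Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how small the support of a solution to $\Delta u+Vu=0$ in $\Z^d$ can be. For any potential $V$, a solution with $u(0)\ne0$ is nonzero at $c_dN^{\lceil d/2\rceil}$ or more points of the ball of radius $N$. This is sharp in every dimension and proves a conjecture of Li. The bound replaces the exponent $\log_2(d)-7$ of Krymskii and removes the logarithmic loss from the estimate of Liu, Shi and Zhang.

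For bounded potentials the same count holds for the points where $|u|\ge e^{-CN^2}|u(0)|$.

By a different method we also find $c_dN^{d/2}$ points where $|u|\ge e^{-CN\ln N}|u(0)|$. For even $d$ this number is again the best possible.
\end{abstract}

\section{Introduction}

Bourgain and Kenig \cite{BK05} derived localization for the continuous Anderson--Bernoulli model from a quantitative unique continuation theorem. On the lattice a solution may vanish at most points, so one has to count the points where it is not small. Estimates of this kind led to localization near the edge of the spectrum in $\Z^2$ \cite{DS20}, in $\Z^3$ \cite{LZ22}, and recently in all dimensions \cite{LLZ26}. The estimates in \cite{DS20} and \cite{LLZ26} use the randomness of the potential. Here we consider the deterministic problem.

Let $u$ and $V$ be complex-valued, and let
\begin{equation}\label{eq:Sch}
\sum_{i=1}^d\bigl(u(x+e_i)+u(x-e_i)\bigr)-2du(x)+V(x)u(x)=0.
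\end{equation}
We write $|x|=\sum|x_i|$, $B_r(y)=\{x\in\Z^d:|x-y|\le r\}$ and $B_r=B_r(0)$. The discrete dimension of a set $X$ is $\limsup_{r\to\infty}\ln|X\cap B_r|/\ln r$.

Krymskii \cite{Kry24} proved that the support of a nonzero solution has dimension at least $\log_2(d)-7$. His proof uses only the fact that a zero of $u$ cannot have exactly one neighbor in $\supp u$. Answering a question of Malinnikova, he also found sets of dimension $\log_2(d)+1$ with this property, so it cannot give much more. The sparsest known solutions, however, have supports of dimension $\lceil d/2\rceil$.

\medskip
\noindent\textbf{Conjecture of Li} \cite[Conjecture 1.2]{Li26a}\textbf{.} A solution in a box of radius $N$ which is nonzero at the center is nonzero at $c_dN^{\lceil d/2\rceil}$ or more points of the box.
\medskip

Li \cite{Li26b} proved the analogous bound for a model equation on a simplex, and Wang \cite{W26} studied the case of constant potentials. The strongest general result known to us is due to Liu, Shi and Zhang \cite[Theorem 2.4]{LSZ26}. For $d\ge3$, $|V|\le K$ and large $N$ they show that
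\begin{equation}\label{eq:LSZ}
\bigl|\{x\in[-N,N]^d:\ |u(x)|\ge e^{-C(d,K)N^2}|u(0)|\}\bigr|\ge c_d\,\frac{N^{\lceil d/2\rceil}}{\ln N}.
\end{equation}
For $d=3$, Li and Zhang \cite{LZ22} had obtained the same count at the level $e^{-CN^3}$, and also $N^p$ points, with some $p>3/2$, at the level $e^{-CN}$.

Our results are as follows. In Section \ref{3} we prove Li's conjecture, in all dimensions and with no assumption on $V$ (Theorem \ref{main}). We show more: some coordinate projection of the support, of dimension at least $\lceil d/2\rceil$, has positive density. In Section \ref{4} we remove the logarithm from \eqref{eq:LSZ} (Theorem \ref{quant}). The example recalled in Section \ref{2} shows that both counts are sharp.

In Section \ref{5} we raise the level from $e^{-CN^2}$ to $e^{-CN\ln N}$ and find $c_dN^{d/2}$ points above it (Theorem \ref{exp}). For even $d$ this improves both the level and the count in \eqref{eq:LSZ}, and the count is sharp. Above the level $e^{-N}$ we get $c(N/\ln N)^{d/2}$ points. For $d=3$ the estimate of \cite{LZ22} at the exponential level is better than this.

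We do not know whether there are always $cN^{\lceil d/2\rceil}$ points above the level $e^{-CN}$. We miss this statement by a power of $\ln N$ for even $d$, and by a further factor $N^{1/2}$ for odd $d$. Also, we use the equation and not only the shape of the support, so the bounds of \cite{Kry24} for Malinnikova's combinatorial question are not affected.

Sections \ref{3} and \ref{4} use an idea of Li \cite{Li26b}: apply, one coordinate at a time, the fact that a polynomial cannot have few Taylor coefficients both at $0$ and at $1$. In \cite{Li26b,LSZ26} this gives an estimate on a simplex, which \cite{LSZ26} then transfers to $\Z^d$. We work in $\Z^d$ directly and count the centers of empty balls instead of the points of the support. The factorial weights of Section \ref{5} also appear in \cite{Li26b}. The argument there is a different one, in the spirit of Carleman estimates and of the Alexandrov--Bakelman--Pucci method.

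\medskip
\noindent\textbf{Notation.} Put $A_iu(x)=u(x+e_i)+u(x-e_i)$. For $I\subset\{1,\dots,d\}$ let $A_I=\sum_{i\in I}A_i$, with $A_\emptyset=0$ and $A_I^0=\mathrm{Id}$, and let $A=\sum_{i=1}^dA_i$. These operators commute, and \eqref{eq:Sch} reads
\[
Au=Wu,\qquad W=2d-V.
\]
The projection onto the coordinates from $I$ is denoted by $\pi_I$; the image of $\pi_\emptyset$ is one point. Positive constants $c_d,C_d$ depend only on $d$ and may change from line to line. The equation will be needed only in $B_{N-1}$, so all our results apply to solutions in the box $[-N,N]^d$, whatever the boundary conditions.

\section{Example}\label{2}

The following example is known; see \cite{J07} for $d=2$ and \cite[Proposition 2.3]{Li26a} for sparse solutions in all dimensions.

\begin{prop}\label{ex}
For every $d$ there is a solution to \eqref{eq:Sch} with constant $V$ such that $u(0)=1$ and $|\supp u\cap B_N|\le(2N+1)^{\lceil d/2\rceil}$ for all $N$.
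\end{prop}

\begin{proof}
Let $v(s,t)=(-1)^t$ if $s=t$ and $v(s,t)=0$ otherwise. A point of $\Z^2$ has either no neighbors on the diagonal or two consecutive ones, so $(A_1+A_2)v=0$. The function $u(x)=\prod_{i\le d/2}v(x_{2i-1},x_{2i})$ satisfies $Au=0$ for even $d$ and $Au=2u$ for odd $d$. A point of its support is determined by its coordinates with odd indices.
\end{proof}

\section{Optimality for arbitrary potentials}\label{3}

\begin{thm}\label{main}
Let $N\ge1$, let $u$ satisfy \eqref{eq:Sch} in $B_{N-1}$ with an arbitrary potential, and let $u(0)\neq0$. Then the set $X=\supp u\cap B_N$ satisfies
\begin{equation}\label{eq:proj}
\sum_{I\subset\{1,\dots,d\}}|\pi_IX|\,|\pi_{I^c}X|\ge4^{-d}|B_{N/2}|.
\end{equation}
Consequently $|\pi_IX|\ge c_dN^{|I|}$ for some $I$ with $|I|\ge\lceil d/2\rceil$, and
\[
|X|\ge c_dN^{\lceil d/2\rceil}.
\]
\end{thm}

By Proposition \ref{ex}, the lowest possible dimension of the support of a nonzero solution in $\Z^d$ is therefore exactly $\lceil d/2\rceil$.

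\subsection{Start of proof}

We need a classical consequence of Rolle's theorem, which underlies P\'olya's theorem on two-point interpolation \cite{P31}. Part (b) is the Pascal uncertainty principle of \cite{Li26b}.

\begin{lemma}\label{rolle}
Let $q$ be a nonzero polynomial of degree $D$.

(a) If $q$ is real and has $Z$ zeros in $(0,1)$, counted with multiplicity, then
\[
Z+\bigl|\{(j,z):0\le j<D,\ z\in\{0,1\},\ q^{(j)}(z)=0\}\bigr|\le D.
\]

(b) If $q$ is complex, at least $D+2$ of the numbers $q^{(j)}(0)$, $q^{(j)}(1)$, $0\le j\le D$, are nonzero.
\end{lemma}

\begin{proof}
Let $q^{(j)}$ have $Z_j$ zeros in $(0,1)$ and vanish at $m_j$ of the two endpoints. Rolle's theorem gives $Z_{j+1}\ge Z_j+m_j-1$ for $j<D$. Since $Z_D=0$, summation gives (a). For (b), make $q$ monic and apply (a) to the polynomial formed by the real parts of its coefficients. At most $D$ of the $2D+2$ numbers vanish.
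\end{proof}

Call a pair $(y,k)$, where $y\in\Z^d$ and $k\ge0$ is an integer, \emph{empty} if $|y|+k\le N$ and $u=0$ on $B_{k-1}(y)$. If $(y,k)$ is empty and $|t|\le k$, then $(y+te_j,k-|t|)$ is empty too.

\begin{defn}\label{Ej}
For $0\le j\le d$ let $E_j$ be the set of points $y$ for which there exist an empty pair $(y,k)$, a set $I\subset\{1,\dots,j\}$, an integer $m\ge0$ and a vector $\gamma\in\Z^d$ such that
\begin{equation}\label{eq:Ej}
\gamma_1=\dots=\gamma_j=0,\qquad m+|\gamma|=k,\qquad (A_I^mu)(y+\gamma)\ne0.
\end{equation}
\end{defn}

We have $B_{N/2}\subset E_0$. Indeed, for $y\in B_{N/2}$ let $y+\gamma$ be a nearest point of $\supp u$. Then $|\gamma|\le|y|$, and we may take $k=|\gamma|$, $m=0$, $I=\emptyset$.

\subsection{The main lemma in the proof of Theorem \ref{main}}

\begin{lemma}\label{step}
For $1\le j\le d$ we have $|E_{j-1}|\le4|E_j|$.
\end{lemma}

\begin{proof}
We claim that every $y\in E_{j-1}$ belongs to a lattice segment parallel to $e_j$ in which at least half of the points lie in $E_j$.

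Take $k,I,m,\gamma$ from the definition of $E_{j-1}$. If $\gamma_j=0$, then $y\in E_j$ and the segment $\{y\}$ will do. Otherwise we may assume by symmetry that $\gamma_j>0$. Put $\gamma'=\gamma-\gamma_je_j$ and $r=k-|\gamma'|=m+\gamma_j$. For $1\le t\le r$ define
\[
a_t=(A_I^{r-t}u)(y+te_j+\gamma'),\qquad b_t=(A_{I\cup\{j\}}^{r-t}u)(y+te_j+\gamma').
\]
Then $a_{\gamma_j}\neq0$. Since the pair $(y+te_j,k-t)$ is empty,
\begin{equation}\label{eq:ab}
y+te_j\in E_j\quad\text{whenever $a_t\ne0$ or $b_t\ne0$.}
\end{equation}

Expanding the power of $A_I+A_j$ gives
\begin{equation}\label{eq:expand}
b_t=\sum_{\substack{p,q\ge0\\p+q\le r-t}}\frac{(r-t)!}{p!\,q!\,(r-t-p-q)!}\,(A_I^{r-t-p-q}u)\bigl(y+(t+p-q)e_j+\gamma'\bigr).
\end{equation}
If $q\ge1$, then $|t+p-q|\le t+p+q-2$, because $t\ge1$. Such a term involves only values of $u$ in $B_{k-2}(y)$, and so it vanishes. The terms with $q=0$ give
\begin{equation}\label{eq:pascal}
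b_t=\sum_{s=t}^r\binom{r-t}{s-t}a_s.
\end{equation}
Consider the polynomial $f(z)=\sum_{s=1}^r\binom rsa_sz^s$. Since $\binom rs\binom st=\binom rt\binom{r-t}{s-t}$, we have
\begin{equation}\label{eq:jets}
\frac{f^{(t)}(0)}{t!}=\binom rta_t,\qquad \frac{f^{(t)}(1)}{t!}=\binom rt\sum_{s=t}^r\binom{r-t}{s-t}a_s\qquad(1\le t\le r).
\end{equation}
Let $n=\deg f$, so that $1\le n\le r$. By Lemma \ref{rolle}(b) for $f'$, at least $n+1$ of the numbers $a_t,b_t$ with $1\le t\le n$ are nonzero. By \eqref{eq:ab}, at least $(n+1)/2$ of the points $y,y+e_j,\dots,y+ne_j$ lie in $E_j$. This proves the claim.

The finite set $E_{j-1}$ is thus covered by such segments. A minimal subcover contains no point three times, since among three segments of a line with a common point one lies in the union of the other two. Hence the total number of points in its segments is at most $2\cdot2|E_j|$.
\end{proof}

\subsection{End of proof of Theorem \ref{main}}

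We now know that $|E_d|\ge4^{-d}|B_{N/2}|$. If $y\in E_d$, then $(A_I^ku)(y)\ne0$ for some $I$ and some empty pair $(y,k)$. This is the place where the equation enters. As $A=A_I+A_{I^c}$,
\begin{equation}\label{eq:swap}
A_I^ku-(-A_{I^c})^ku=\sum_{i=0}^{k-1}A_I^i(-A_{I^c})^{k-1-i}Au.
\end{equation}
The value of the right side at $y$ depends only on the values of $Au$ in $B_{k-1}(y)\subset B_{N-1}$, where $Au=Wu=0$. Therefore $(A_{I^c}^ku)(y)\ne0$ as well.

The number $(A_I^ku)(y)$ is a combination of values $u(x)$ with $x\in B_k(y)\subset B_N$ and $\pi_{I^c}x=\pi_{I^c}y$. So $\pi_{I^c}y\in\pi_{I^c}X$, and in the same way $\pi_Iy\in\pi_IX$. For a given $I$ there are $|\pi_IX|\,|\pi_{I^c}X|$ points with these two properties. This proves \eqref{eq:proj}.

One of the terms in \eqref{eq:proj} is at least $8^{-d}|B_{N/2}|\ge c_dN^d$. Exchanging $I$ and $I^c$ if necessary, we may assume that $|I|\ge\lceil d/2\rceil$. Since $|\pi_{I^c}X|\le(2N+1)^{d-|I|}$, we obtain $|X|\ge|\pi_IX|\ge c_dN^{|I|}$. \qed

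\begin{rem}
The proof does not apply to the $\Z_2$-valued harmonic functions of \cite{Kry24}, because Lemma \ref{rolle} fails in characteristic $2$. There $(1+z)^{2^n}=1+z^{2^n}$.
\end{rem}

\section{Optimality for the set of large values}\label{4}

\begin{thm}\label{quant}
Let $N\ge1$, let $u$ satisfy \eqref{eq:Sch} in $B_{N-1}$ with $|V|\le K$, and let $u(0)\ne0$. There is $C=C(d,K)$ such that the set
\[
X=\{x\in B_N:|u(x)|\ge e^{-CN^2}|u(0)|\}
\]
satisfies \eqref{eq:proj} with $16^{-d}$ in place of $4^{-d}$. In particular, $|X|\ge c_dN^{\lceil d/2\rceil}$.
\end{thm}

We first prove a stable substitute for Lemma \ref{rolle}(b). Related quantitative statements are proved in \cite{LSZ26} by means of shifted Schur polynomials. In this section $\|g\|$ is the largest absolute value of a coefficient of the polynomial $g$.

\begin{lemma}\label{stable}
There is an absolute constant $C_0\ge1$ with the following property. Let $S\subset\Z_{\ge0}$ satisfy $|S\cap[0,l)|\le l/4$ for all integers $l\ge1$. If a complex polynomial $g$ of degree at most $n$ satisfies
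\[
|g^{(t)}(0)|\le\varepsilon\,t!\quad\text{and}\quad|g^{(t)}(1)|\le\varepsilon\,t!\qquad\text{for all }t\in\Z_{\ge0}\setminus S,
\]
then $\|g\|\le C_0^{n+1}\varepsilon$.
\end{lemma}

\begin{proof}
At the cost of doubling $C_0$ we may assume that $g$ is real. We use the standard inequality
\begin{equation}\label{eq:gelfond}
\|h\|\,\|q\|\le2^n\sqrt{n+1}\,\|hq\|\le16^n(n+1)^{3}\int_0^1|hq|\qquad(\deg hq\le n).
\end{equation}
Its first part follows from the multiplicativity of the Mahler measure. For the second part, expand $hq$ in the Legendre polynomials of $[0,1]$; the $k$-th of them is bounded by $1$ on $[0,1]$ and has coefficients at most $8^k$ in absolute value.

We argue by induction on $n$. For $n\le2$ there is nothing to prove, because $0,1,2\notin S$. For $n\ge3$ put $l=\lceil2(n+1)/3\rceil$, so that $l\le\frac56(n+1)$. Write $g=g_1+g_2$, where $g_2$ consists of the terms of degree at least $l$. We claim that
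\begin{equation}\label{eq:top}
\|g_2\|\le C_1^{n+1}\varepsilon
\end{equation}
with an absolute constant $C_1\ge1$.

We may assume that $h=g^{(l)}$ is nonzero. Let it have $m\le n-l$ zeros in $(0,1)$, counted with multiplicity. Impose the following linear conditions on a real polynomial $q$: it vanishes at these zeros to at least the same order, and
\[
q^{(j)}(0)=q^{(j)}(1)=0\qquad\text{for all $j\ge0$ with }l-1-j\in S.
\]
There are at most $n-l+l/2\le l-1$ conditions. So a nonzero solution $q$ of the least possible degree $D$ has $D\le l-1$.

For polynomials of degree less than $D$ the endpoint conditions with $j\ge D$ hold automatically. By the minimality of $D$, the remaining conditions number at least $D$. Lemma \ref{rolle}(a) then shows that $q$ has at most $m$ zeros in $(0,1)$. Thus $q$ and $h$ have the same zeros there, with the same multiplicities, and $hq$ does not change sign on $[0,1]$. Integrating by parts $l$ times, we get
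\[
\int_0^1|hq|=\Bigl|\sum_{j=0}^{l-1}(-1)^j\bigl[g^{(l-1-j)}q^{(j)}\bigr]_0^1\Bigr|\le2\sum_{j=0}^{l-1}\varepsilon\,(l-1-j)!\cdot j!\,2^l\|q\|\le2^{l+1}l!\,\varepsilon\|q\|,
\]
since the terms with $l-1-j\in S$ vanish. Together with \eqref{eq:gelfond} and $\|h\|\ge l!\,\|g_2\|$, this proves \eqref{eq:top}.

Now $|g_2^{(t)}(z)|\le t!\,2^{n+1}\|g_2\|$ for $z\in\{0,1\}$. Hence $g_1$, whose degree is at most $l-1<n$, satisfies the hypothesis with $(4C_1)^{n+1}\varepsilon$ in place of $\varepsilon$. By induction $\|g_1\|\le C_0^l(4C_1)^{n+1}\varepsilon$. This is at most $C_0^{n+1}\varepsilon$ if $C_0\ge(4C_1)^6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}]
Let $u(0)=1$ and $L=9C_0$. Put $\lambda=C_2N$, where $C_2=C_2(d,K)$ is so large that
\begin{equation}\label{eq:lambda}
2N(2d)^N(2d+K)e^{-\lambda}\le L^{-dN}.
\end{equation}
Call a triple $(y,k,\theta)$ \emph{almost empty} if $|y|+k\le N$, $\theta\ge e^{-\lambda N}$, and $|u|\le e^{-\lambda}\theta$ on $B_{k-1}(y)$. Define $E_j$ as in Definition \ref{Ej}, using almost empty triples and replacing the last condition in \eqref{eq:Ej} by
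\[
|(A_I^mu)(y+\gamma)|\ge\theta L^{-jN}.
\]

Again $B_{N/2}\subset E_0$. Indeed, for $y\in B_{N/2}$ let $x=y+\gamma$ maximize $|u(x)|e^{-\lambda|x-y|}$ over the ball $B_{|y|}(y)$, which contains $0$. Then the triple $(y,|\gamma|,|u(x)|)$ is almost empty.

Next we show that $|E_{j-1}|\le16|E_j|$. Let $y\in E_{j-1}$. If $\gamma_j=0$, then $y\in E_j$. Otherwise assume that $\gamma_j>0$ and define $r,a_t,b_t,f$ as in Lemma \ref{step}. Put $\tau=\theta L^{-jN}$, so that $|a_{\gamma_j}|\ge L^N\tau$. The terms of \eqref{eq:expand} with $q\ge1$ now contribute at most $(2d)^Ne^{-\lambda}\theta\le\tau$. So \eqref{eq:pascal} holds with an error at most $\tau$.

Let $S=\{t\ge0:y+(t+1)e_j\in E_j\}$. If $t\notin S$ and $t<r$, then $|a_{t+1}|,|b_{t+1}|<\tau$. By \eqref{eq:jets}, the polynomial $g=f'$ satisfies
\[
|g^{(t)}(0)|,\ |g^{(t)}(1)|\le N2^N\cdot2\tau\,t!\le8^N\tau\,t!\qquad\text{for all }t\notin S.
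\]
On the other hand, $\deg g\le N-1$ and $\|g\|\ge|a_{\gamma_j}|>C_0^N8^N\tau$. By Lemma \ref{stable} there is $l\ge1$ with $|S\cap[0,l)|>l/4$. Hence at least one eighth of the points $y,y+e_j,\dots,y+le_j$ lie in $E_j$. The covering argument of Lemma \ref{step} gives $|E_{j-1}|\le16|E_j|$.

Finally, let $y\in E_d$, so that $|(A_I^ku)(y)|\ge\theta L^{-dN}$ for some $I$ and some almost empty $(y,k,\theta)$. The right side of \eqref{eq:swap} at $y$ has absolute value at most $N(2d)^N(2d+K)e^{-\lambda}\theta$. By \eqref{eq:lambda}, $|(A_{I^c}^ku)(y)|\ge\frac12\theta L^{-dN}$. So each of the expressions $(A_I^ku)(y)$ and $(A_{I^c}^ku)(y)$ involves a value of $u$ of absolute value at least
\[
\tfrac12(2d)^{-N}L^{-dN}\theta\ge e^{-\lambda}\theta\ge e^{-2C_2N^2}.
\]
With $C=2C_2$ we get $\pi_Iy\in\pi_IX$ and $\pi_{I^c}y\in\pi_{I^c}X$, and we finish as in Theorem \ref{main}.
\end{proof}

\section{Optimality at an almost exponential level}\label{5}

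Lemma \ref{stable} loses an exponential factor. This forced us to take $\lambda$ of order $N$ and produced the level $e^{-CN^2}$. We now give an argument that needs only polynomial precision.

\begin{thm}\label{exp}
Let $N\ge2$, let $u$ satisfy \eqref{eq:Sch} in $B_{N-1}$ with $|V|\le K$, and let $u(0)\ne0$. There is $C=C(d,K)$ such that
\[
\bigl|\{x\in B_N:|u(x)|\ge e^{-CN\ln N}|u(0)|\}\bigr|\ge c_dN^{d/2}.
\]
\end{thm}

\begin{cor}
Under the same assumptions, $|u|\ge e^{-N}|u(0)|$ at $c(d,K)(N/\ln N)^{d/2}$ or more points of $B_N$.
\end{cor}

\begin{proof}
We may assume that $C\ge2$. Apply the theorem in the ball of radius $\lfloor N/(C\ln N)\rfloor$. If this radius is less than $2$, then $N$ is bounded in terms of $d$ and $K$, and the point $0$ suffices.
\end{proof}

\subsection{Start of proof}

Let $u(0)=1$, and let $X$ be the set in Theorem \ref{exp}. Since $0\in X$, we may assume that $N$ is large in terms of $d$. We construct a family of probability measures, each of which gives $X$ mass at least $1/2$. Then we show that on average they give little mass to any single point.

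Let $Y$ be the set of $y\in(\Z+\frac12)^d$ with $|y|\le N/2$, so that $|Y|\ge c_dN^d$. For $y\in Y$ and $x\in\Z^d$ put
\[
\beta_y(x)=\bigl(|x_i-y_i|-\tfrac12\bigr)_{i=1}^d\in\Z_{\ge0}^d.
\]
The ball $B_{|y|}(y)$ contains $0$ and is contained in $B_N$. It consists of the points with $|\beta_y(x)|\le R$, where $R=|y|-d/2$. Fix $t=\bigl((3d+K)N^d\bigr)^{-2}\le1/9$. For $\nu\in[0,1]^d$ define the weights
\[
w_\nu(\beta)=\frac{t^{|\beta|}e^{\nu\cdot\beta}}{\beta!},\qquad\text{where }\beta!=\prod\beta_i!,
\]
and the probability measure on $B_{|y|}(y)$
\[
\mu_{y,\nu}(x)=\frac{|u(x)|^2w_\nu(\beta_y(x))}{Z},\qquad Z=\sum_{x'\in B_{|y|}(y)}|u(x')|^2w_\nu(\beta_y(x')).
\]
We have $w_\nu\le1$, and the term $x'=0$ gives $Z\ge t^N/N!$. So the complement of $X$ has mass at most $|B_N|\,e^{-2CN\ln N}N!\,t^{-N}$. If $C=C(d,K)$ is large enough, then
\begin{equation}\label{eq:half}
\mu_{y,\nu}(X)\ge\tfrac12\qquad\text{for all $y$ and $\nu$.}
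\end{equation}

To use the equation we pass to the Bargmann--Fock space. Let $d\Gamma$ be the Gaussian probability measure on $\C^d$ with density $\pi^{-d}\exp(-\sum|z_i|^2)$. From now on $\|f\|$ is the norm of a polynomial $f(z_1,\dots,z_d)$ in $L^2(d\Gamma)$. The monomials $\phi_\beta=z^\beta/\sqrt{\beta!}$ are orthonormal, and we write $f=\sum f_\beta\phi_\beta$. For $b\in\R^d$ the operator $\partial_b=\sum b_i\,\partial/\partial z_i$ is adjoint to the multiplication by $b\cdot z$. Real rotations of the variables preserve the norm and the degree. The Euclidean length of $b$ is denoted by $|b|_2$.

\begin{lemma}\label{fock}
Fix $y$, $\nu$ and $\sigma\in\{-1,1\}^d$. Let $x(\beta)$ be the lattice point with coordinates $y_i+\sigma_i(\beta_i+\frac12)$, and put
\[
f=Z^{-1/2}\sum_{|\beta|\le R}u(x(\beta))\sqrt{w_\nu(\beta)}\,\phi_\beta,\qquad c_i=e^{-\nu_i/2}.
\]
Then $|f_\beta|^2=\mu_{y,\nu}(x(\beta))$ for $|\beta|\le R$, and $\|\partial_cf\|\le N^{-d}$.
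\end{lemma}

\begin{proof}
The first statement is clear. We have $\partial\phi_{\beta+e_i}/\partial z_i=\sqrt{\beta_i+1}\,\phi_\beta$ and $(\beta_i+1)w_\nu(\beta+e_i)=te^{\nu_i}w_\nu(\beta)$. Hence
\[
\partial_cf=\sqrt{t/Z}\sum_{|\beta|\le R-1}\Bigl(\sum_iu(x(\beta)+\sigma_ie_i)\Bigr)\sqrt{w_\nu(\beta)}\,\phi_\beta.
\]
Here $x(\beta)\in B_{N-1}$, so the inner sum equals $(Wu)(x(\beta))-\sum_iu(x(\beta)-\sigma_ie_i)$. The point $x'=x(\beta)-\sigma_ie_i$ lies in $B_{|y|}(y)$. We have $\beta_y(x')=\beta-e_i$ if $\beta_i\ge1$, and $\beta_y(x')=\beta$ if $\beta_i=0$. In both cases $w_\nu(\beta)\le w_\nu(\beta_y(x'))$, as $et\le1$. The triangle inequality gives $\|\partial_cf\|\le\sqrt t\,(2d+K+d)=N^{-d}$.
\end{proof}

\subsection{The main lemma in the proof of Theorem \ref{exp}}

The next lemma is an uncertainty principle: the narrower the distribution of the coefficients of an approximate solution to $\partial_cf=0$, the smaller each coefficient must be.

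\begin{lemma}\label{key}
Let $c\in[\frac12,1]^d$, let $\ell_1,\dots,\ell_d\in[-1,1]^d$ be linearly independent, and let $\alpha\in\Z_{\ge0}^d$, $|\alpha|\le N$. Suppose that a polynomial $f$ of degree at most $N$ satisfies
\[
\|\partial_cf\|\le N^{-d},\qquad\sum_\beta|f_\beta|^2e^{|\ell_j\cdot(\beta-\alpha)|}\le6\quad(j=1,\dots,d).
\]
Then
\begin{equation}\label{eq:key}
|f_\alpha|^2\le\frac{C_d}{|\det(\ell_1,\dots,\ell_d)|\prod_i\sqrt{\alpha_i+1}}.
\end{equation}
\end{lemma}

\begin{proof}
In suitably rotated coordinates $\zeta$ we have $\partial_c=|c|_2\,\partial/\partial\zeta_1$. Let $g$ be the sum of the terms of $f$ that do not contain $\zeta_1$. Then $\partial_cg=0$, $\deg g\le N$, and $\|f-g\|\le\|\partial_cf\|/|c|_2\le2N^{-d}$. The right side of \eqref{eq:key} is at least $c_dN^{-d/2}$, so it is enough to prove \eqref{eq:key} for $g_\alpha$.

Fix $\ell\in\{\ell_1,\dots,\ell_d\}$, and let $b\in\R^d$ be the coordinatewise product of $c$ and $\ell$. Let $\Lambda$ be the operator which multiplies $\phi_\beta$ by $\ell\cdot(\beta-\alpha)$. It is the sum of a constant and the operators $z_i\,\partial/\partial z_i$ taken with the coordinates of $\ell$ as coefficients. Hence $[\partial_c,\Lambda]=\partial_b$. For $0\le m\le d$ our assumptions give
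\[
\|\Lambda^mg\|\le\|\Lambda^mf\|+(2N)^m\|f-g\|\le C_d.
\]
Since $\partial_b$ commutes with $\partial_c$, the $m$-fold commutator of $\partial_c$ with $\Lambda^m$ equals $m!\,\partial_b^m$. As $\partial_cg=0$, this gives
\[
\partial_c^m\Lambda^mg=m!\,\partial_b^mg,\qquad\partial_c^{m+1}\Lambda^mg=0.
\]
By the second identity, $\Lambda^mg$ has degree at most $m$ in $\zeta_1$. Therefore
\[
m!\,\|\partial_b^mg\|=\|\partial_c^m\Lambda^mg\|\le|c|_2^m\sqrt{m!}\,\|\Lambda^mg\|\le C_d.
\]
By the Leibniz rule,
\[
\|(b\cdot z)^dg\|^2=\bigl\langle\partial_b^d\bigl((b\cdot z)^dg\bigr),g\bigr\rangle=\sum_{m=0}^d\binom dm\frac{d!}{m!}\,|b|_2^{2(d-m)}\|\partial_b^mg\|^2\le C_d.
\]

Let $b^1,\dots,b^d$ be the vectors $b$ corresponding to $\ell_1,\dots,\ell_d$, and put $\omega(z)=1+\sum_j|b^j\cdot z|^{2d}$. We have shown that $\int|g|^2\omega\,d\Gamma\le C_d$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
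|g_\alpha|^2=\Bigl|\int g\,\overline{\phi_\alpha}\,d\Gamma\Bigr|^2\le C_d\int\frac{|\phi_\alpha|^2}{\omega}\,d\Gamma.
\end{equation}
Write $z_k=\rho_ke^{i\theta_k}$. Under the probability measure $|\phi_\alpha|^2d\Gamma$ the variables $\rho_k,\theta_k$ are independent, the $\theta_k$ are uniform, and
\begin{equation}\label{eq:rho}
\mathbb E\,\rho_k^{-1}=\frac1{\alpha_k!}\int_0^\infty s^{\alpha_k-1/2}e^{-s}\,ds\le\frac{C_d}{\sqrt{\alpha_k+1}}.
\end{equation}

Fix the radii $\rho_k$. The function $\omega$ does not change when the same angle $\varphi$ is added to all the $\theta_k$. Also, by compactness, $\int_0^{2\pi}\prod_k|\sin(\theta_k+\varphi)|\,d\varphi\ge c_d$ for every $\theta$. Consequently
\[
\int_{[0,2\pi]^d}\frac{d\theta}{\omega(z)}\le C_d\int_{[0,2\pi]^d}\frac{\prod_k|\sin\theta_k|}{\omega(z)}\,d\theta\le\frac{C_d}{\prod_k\rho_k}\int_{\R^d}\frac{d\xi}{\omega(\xi)}=\frac{C_d}{|\det(b^1,\dots,b^d)|\prod_k\rho_k}.
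\]
In the second step we used $\omega(z)\ge\omega(\operatorname{Re}z)$ and substituted $\xi_k=\rho_k\cos\theta_k$. Finally, $|\det(b^1,\dots,b^d)|\ge2^{-d}|\det(\ell_1,\dots,\ell_d)|$. Averaging over the radii with \eqref{eq:rho} and inserting the result into \eqref{eq:CS}, we obtain \eqref{eq:key}.
\end{proof}

\subsection{End of proof of Theorem \ref{exp}}

The determinant in \eqref{eq:key} disappears after integration in $\nu$.

\begin{lemma}\label{avg}
If $y\in Y$, $x\in B_{|y|}(y)$ and $\alpha=\beta_y(x)$, then
\[
\int_{[0,1]^d}\mu_{y,\nu}(x)\,d\nu\le\frac{C_d}{\prod_i\sqrt{\alpha_i+1}}.
\]
\end{lemma}

\begin{proof}
We may assume that $u(x)\ne0$. The function $U(\nu)=-\ln\mu_{y,\nu}(x)$ satisfies
\begin{equation}\label{eq:U}
e^{U(\nu+\ell)-U(\nu)}=\sum_{x'}\mu_{y,\nu}(x')\,e^{\ell\cdot(\beta_y(x')-\alpha)}.
\end{equation}
In particular, it is smooth and convex. Let $U_*$ be its minimum on $[0,1]^d$, and consider the convex body $P=\{\nu\in[0,1]^d:U(\nu)\le U_*+1\}$. For $s\ge1$ the set where $U\le U_*+s$ is contained in the $s$-fold dilate of $P$ about a point of minimum. Hence
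\begin{equation}\label{eq:section}
\int_{[0,1]^d}e^{-U}\,d\nu\le C_d\,e^{-U_*}\operatorname{vol}P.
\end{equation}

By John's theorem \cite{J48}, every convex body $P\subset\R^d$ contains an ellipsoid of volume at least $d^{-d}\operatorname{vol}P$. Let $\nu_0$ be its center and $\ell_1,\dots,\ell_d$ its semi-axes. Then $\nu_0\pm\ell_j\in P$, $\ell_j\in[-1,1]^d$, and $|\det(\ell_1,\dots,\ell_d)|\ge c_d\operatorname{vol}P$. By \eqref{eq:U},
\[
\sum_{x'}\mu_{y,\nu_0}(x')\,e^{|\ell_j\cdot(\beta_y(x')-\alpha)|}\le2e<6.
\]
Take the polynomial $f$ of Lemma \ref{fock} with $\nu=\nu_0$ and $\sigma_i=\operatorname{sign}(x_i-y_i)$, so that $x=x(\alpha)$. It satisfies all the assumptions of Lemma \ref{key}. Therefore
\[
e^{-U_*}\le e\cdot\mu_{y,\nu_0}(x)=e\,|f_\alpha|^2\le\frac{C_d}{\operatorname{vol}P\,\prod_i\sqrt{\alpha_i+1}}.
\]
It remains to insert this into \eqref{eq:section}.
\end{proof}

Now integrate \eqref{eq:half} in $\nu$ and sum over $y\in Y$. For given $x$ and $\alpha$ there are at most $2^d$ points $y$ with $\beta_y(x)=\alpha$. So Lemma \ref{avg} gives
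\[
c_dN^d\le\frac{|Y|}2\le\sum_{x\in X}\sum_{y\in Y}\int_{[0,1]^d}\mu_{y,\nu}(x)\,d\nu\le C_d\,|X|\Bigl(\sum_{a=0}^N\frac1{\sqrt{a+1}}\Bigr)^d\le C_d\,|X|\,N^{d/2}.
\]
Thus $|X|\ge c_dN^{d/2}$, and Theorem \ref{exp} is proved. \qed

\begin{thebibliography}{99}

\bibitem{BK05} J. Bourgain and C. E. Kenig, \emph{On localization in the continuous Anderson--Bernoulli model in higher dimension}, Invent. Math. \textbf{161} (2005), 389--426.

\bibitem{DS20} J. Ding and C. K. Smart, \emph{Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice}, Invent. Math. \textbf{219} (2020), 467--506.

\bibitem{J07} S. Jitomirskaya, \emph{Ergodic Schr\"odinger operators (on one foot)}, Proc. Sympos. Pure Math. \textbf{76}, Amer. Math. Soc., 2007.

\bibitem{J48} F. John, \emph{Extremum problems with inequalities as subsidiary conditions}, Studies and Essays Presented to R. Courant, Interscience, 1948, 187--204.

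\bibitem{Kry24} S. T. Krymskii, \emph{On the lowest possible dimension of supports of solutions to the discrete Schrodinger equation}, arXiv:2401.02800.

\bibitem{Li26a} L. Li, \emph{On support cardinality for the discrete Schr\"odinger equation}, arXiv:2606.26149.

\bibitem{Li26b} L. Li, \emph{Discrete unique continuation on a simplex}, arXiv:2608.02707.

\bibitem{LLZ26} L. Li, S. Liu and L. Zhang, \emph{Localization near the edge for the lattice Anderson--Bernoulli model on general dimension}, arXiv:2609.30209.

\bibitem{LZ22} L. Li and L. Zhang, \emph{Anderson--Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle}, Duke Math. J. \textbf{171} (2022), 327--415.

\bibitem{LSZ26} S. Liu, Y. Shi and Z. Zhang, \emph{Quantitative unique continuation on simplex and $\Z^n$}, arXiv:2608.11602.

\bibitem{P31} G. P\'olya, \emph{Bemerkung zur Interpolation und zur N\"aherungstheorie der Balkenbiegung}, Z. Angew. Math. Mech. \textbf{11} (1931), 445--449.

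\bibitem{W26} Y. Wang, \emph{Sparse supports of lattice eigenfunctions: quantitative growth and algebraic rigidity}, arXiv:2608.01673.

\end{thebibliography}

\end{document}
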